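\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfv}{\mathfrak{v}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\ab}[1]{{#1}^{\operatorname{ab}}}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

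\begin{document}

\title[Random walks on clusters of polynomial growth]{Scaling limits for random walks on percolation clusters in graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cG$ be a transitive graph of polynomial growth. For every $p>p_c(\cG)$ we prove three results about simple random walk on the infinite cluster of Bernoulli percolation:
(i) the quenched invariance principle;
(ii) the local limit theorem, together with two-sided Gaussian bounds;
(iii) a formula for the dimension of the space of harmonic functions of a given non-integer or linear growth rate.
These results were known for $\bbZ^d$. In general the limit is the diffusion generated by a deterministic sub-Laplacian on the asymptotic cone of $\cG$. Apart from the Gaussian bounds, the results hold for all ergodic percolations satisfying a moment condition.
\end{abstract}

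\maketitle

\section{Introduction and statement of the main results}

Let $\cG=(V,E)$ be a connected, locally finite, vertex-transitive graph whose balls grow polynomially, with degree $Q\ge2$. Keep each edge independently with probability $p>p_c(\cG)$, and let $\cC$ be the infinite cluster. Three questions about the random walk on a typical $\cC$ are treated in this paper.
\begin{itemize}
\item[(i)] Does the rescaled walk converge to a diffusion? On $\bbZ^d$ it does, by Sidoravicius--Sznitman \cite{SS} for $d\ge4$, and by Berger--Biskup \cite{BB} and Mathieu--Piatnitski \cite{MP} for $d\ge 2$.
\item[(ii)] What are the asymptotics of the transition probabilities? On $\bbZ^d$, Gaussian bounds are due to Barlow \cite{Barlow} and the local limit theorem to Barlow--Hambly \cite{BH}.
\item[(iii)] How many harmonic functions of polynomial growth does $\cC$ carry? On $\bbZ^d$ this was answered by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY} for linear growth, and by Armstrong--Dario \cite{AD} in general.
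\end{itemize}
Contreras, Martineau and Tassion \cite{CMT} extended the basic theory of the supercritical phase to all graphs $\cG$ as above. To our knowledge the three questions have remained open in that setting, already for the Heisenberg group.

We first put coordinates on $\cG$. By Trofimov's theorem \cite{Trofimov}, $V$ has an $\operatorname{Aut}(\cG)$-invariant partition into finite blocks such that the group induced on the blocks is finitely generated, virtually nilpotent, and has finite stabilizers. Let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in the induced group, and $\Lambda<\operatorname{Aut}(\cG)$ its preimage. Then $\Gamma$ permutes the blocks freely, with finitely many orbits. A choice of one block in each orbit gives a $\Lambda$-equivariant quasi-isometry
\[
\pi:V\longrightarrow\Gamma
\]
whose fibers all have the same finite size. Fix a finite symmetric generating set $S\ni e$ of $\Gamma$ for which $\pi$ is $1$-Lipschitz. We write $d_S$ for the left-invariant word metric, $B(\gamma,m)$ for its balls, and $|\gamma|=d_S(e,\gamma)$.

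The asymptotic cone of $\Gamma$ is a Carnot group $G_\infty$, with Lie algebra $\mfv_1\oplus\mfv_2\oplus\cdots$ and dilations $\delta_t$ \cite{Pansu}. The convergence to the cone is realized by maps $\scl_n:\Gamma\to G_\infty$, recalled in \S\ref{sub:cone}, where we also normalize the Haar measure. For a vertex $x$ put $\scl_n(x)=\scl_n(\pi(x))$. There is a natural homomorphism $\gamma\mapsto\ab\gamma$ from $\Gamma$ to $\mfv_1$.

A \textbf{sub-Laplacian} is an operator $L=\sum a_{ij}Y_iY_j$, where the $Y_i$ are left-invariant vector fields forming a basis of $\mfv_1$, and the constant matrix $(a_{ij})$ is symmetric and positive definite. It generates a conservative diffusion on $G_\infty$, with a smooth transition density $k_t(g,h)$.

\begin{example}
Let $\cG$ be the standard Cayley graph of the discrete Heisenberg group. Then $Q=4$, the cone is the real Heisenberg group, and in exponential coordinates
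\[
\scl_n(x,y,z)=(x/n,\ y/n,\ z/n^2).
\]
The operator $\frac12(Y_1^2+Y_2^2)$ generates planar Brownian motion together with its L\'evy area. The graph has a symmetry of order four rotating $\mfv_1$, so the limit found below for Bernoulli percolation is this process, run at a speed depending on $p$.
\end{example}

Our proofs use independence only at the very end, so we state the results for a wider class of models. Consider a random set $\omega\subset E$ of \emph{open} edges whose law is invariant and ergodic under $\Lambda$, and which almost surely has exactly one infinite cluster $\cC$. Let $d_\omega$ be the graph distance in $\cC$. For $\gamma\in\Gamma$ let $A(\gamma)$ be the set of $x\in\cC$ that minimize $d_S(\gamma,\pi(x))$, and put
\[
D(\gamma):=1+d_S(\gamma,\pi(\cC))+\operatorname{diam}_{d_\omega}\Big(\bigcup_{s\in S}A(\gamma s)\Big).
\]
We call the percolation \textbf{tame} if $D(e)$ has finite moments of all orders.

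Write $x\sim y$ if $x,y\in\cC$ are joined by an open edge, and let $\mu(x)$ be the number of such $y$. The simple random walk $(X_t)$ in continuous time has generator and heat kernel
\[
\Delta u(x)=\frac1{\mu(x)}\sum_{y\sim x}\big(u(y)-u(x)\big),\qquad q_t(x,y)=\frac{P_x(X_t=y)}{\mu(y)}.
\]

\begin{mthm}\label{T:limit}\hfill{}\\
For a tame percolation on $\cG$, let $L$ and $\theta>0$ be the deterministic sub-Laplacian and constant of Construction~\ref{cons:L}. For almost every $\omega$ the following hold.
\begin{itemize}
\item[{\rm(i)}] If $x_n\in\cC$ and $\scl_n(x_n)\to g$, then under $P_{x_n}$ the process $(\scl_n(X_{n^2t}))_{t\ge0}$ converges in law, in the Skorokhod topology, to the $L$-diffusion started at $g$. The same holds for the walk in discrete time.
\item[{\rm(ii)}] Uniformly for $(t,\scl_n(x),\scl_n(y))$ in compact subsets of $(0,\infty)\times G_\infty^2$, with $x,y\in\cC$,
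\[
n^Q\,q_{n^2t}(x,y)-\theta^{-1}k_t\big(\scl_n(x),\scl_n(y)\big)\longrightarrow0 .
\]
\end{itemize}
\end{mthm}

\begin{construction}\label{cons:L}
A random function on vertices, on edges, or on $\Gamma$ is called \textbf{stationary} if it is unchanged when $\Lambda$ acts simultaneously on its argument and on $\omega$. For a function $u$ on $\cC$ write $\nabla u(x,y)=u(y)-u(x)$.
\begin{itemize}
\item For $\xi\in\mfv_1^*$ put $\ell_\xi(x):=\xi(\ab{\pi(x)})$.
\item Define a quadratic form on $\mfv_1^*$ by minimizing the mean energy over bounded stationary functions $f$ on $\cC$:
\[
a(\xi,\xi):=\inf_f\ \frac12\,\bbE\sum_{x\in\cC,\ \pi(x)=e}\ \sum_{y\sim x}\big(\nabla\ell_\xi(x,y)-\nabla f(x,y)\big)^2 .
\]
\item Put $\theta:=\bbE\sum_{x\in\cC,\ \pi(x)=e}\mu(x)$.
\item With $(\xi_i)$ the basis dual to $(Y_i)$, put $L:=\theta^{-1}\sum_{i,j}a(\xi_i,\xi_j)\,Y_iY_j$.
\end{itemize}
We prove in \S\ref{sub:corrector} that $a$ is positive definite.
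\end{construction}

Let $\cP_k$ be the space of polynomials on $G_\infty$ of weighted degree at most $k$, where coordinates on $\mfv_j$ have weight $j$. For $k<0$ put $\cP_k=0$.

\begin{mthm}\label{T:harmonic}\hfill{}\\
For a tame percolation on $\cG$, almost surely the following holds. Let $\beta\ge0$ and $k=\lfloor\beta\rfloor$. The space of functions on $\cC$ with $\Delta u=0$ and $u(x)=O(1+|\pi(x)|^\beta)$ has dimension at most
\[
\dim\cP_k-\dim\cP_{k-2}.
\]
Equality holds if $\beta$ is not an integer, and also if $\beta\in\{0,1\}$.
\end{mthm}

These dimensions therefore do not depend on the percolation. The next result shows that the whole supercritical phase of the independent model is covered.

\begin{mthm}\label{T:Bernoulli}\hfill{}\\
Bernoulli bond percolation on $\cG$ is tame for every $p\in(p_c(\cG),1]$, so Theorems~\ref{T:limit} and \ref{T:harmonic} apply to it. Moreover there are constants $c,C>0$ such that almost surely, for every $x\in\cC$, all $t\ge t_0(x,\omega)$ and all $y\in\cC$,
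\begin{align*}
q_t(x,y)&\le C\,t^{-Q/2}e^{-c\,d_\omega(x,y)^2/t}&&\text{if }\ d_\omega(x,y)\le t,\\
q_t(x,y)&\ge c\,t^{-Q/2}e^{-C\,d_\omega(x,y)^2/t}&&\text{if }\ d_\omega(x,y)^{3/2}\le t.
\end{align*}
\end{mthm}

We add some comments on the method and on earlier work.

(1) The use of polygonal paths in Theorem~\ref{T:poly} comes from Cantrell and Furman \cite{CF}; see also Cantrell \cite{Cantrell}. They compute the limit of an ergodic family of metrics on $\Gamma$ by averaging and minimizing over the abelianization. They then carry this information to all of $G_\infty$ by an ergodic theorem along \emph{polygonal paths}, which are products of a bounded number of long powers. In Construction~\ref{cons:L} a quadratic form takes the place of their norm. Their pointwise theorem needs bounded cocycles, and our cocycle, the corrector, is only known to be integrable. We therefore move a macroscopic ball along the path instead of a point (Theorem~\ref{T:poly}), and recover pointwise information afterwards from a mean value inequality.

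(2) For deterministic walks on groups of polynomial growth the limit theorems are due to Alexopoulos \cite{Alex}, and the dimension formula appears in \cite{MPTY}. Invariance principles in rough path topology \cite{BBOS} also have limits in nilpotent groups. There the environment is indexed by $\bbZ^d$, whereas ours varies along the commutator subgroup too.

(3) Several tools are borrowed from homogenization theory. The corrector and Tartar's method of oscillating test functions are classical \cite{JKO}; for Carnot groups see \cite{FTT}. Moser iteration under moment conditions comes from \cite{ADS,DNS}. Extending a function from the cluster to the ambient space resembles the coarsening in \cite{AD}. The proof of Theorem~\ref{T:harmonic} is a compactness argument in the tradition of \cite{AL,FO}. Unlike \cite{Barlow,DNS}, we use no isoperimetric inequality on $\cC$. The only input from percolation theory is the local uniqueness theorem of \cite{CMT}, which Gorski and Procaccia \cite{GP} have used to study the distance $d_\omega$.

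(4) The argument gives no rate of convergence. For this reason we do not prove equality in Theorem~\ref{T:harmonic} at the integers $\beta\ge2$. On $\bbZ^d$ that case follows from the quantitative theory of \cite{AD}.

\subsection*{Plan of the paper}\hfill{}\\
Section~\ref{sec:cone} describes the cone and constructs $L$. Section~\ref{sec:prep} supplies the two tools we need: functional inequalities on large balls of the cluster, and the ergodic theorem along thick polygonal paths. The three theorems are proved in Section~\ref{sec:proof}.

\section{The Carnot group and its sub-Laplacian}\label{sec:cone}

Until \S\ref{sub:Bernoulli} we work with a fixed tame percolation. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{The rescaling maps}\label{sub:cone}\hfill{}\\
Let $\mfg$ be the Lie algebra of the Mal'cev completion of $\Gamma$. We identify the completion with $\mfg$ by the exponential map. Choose a splitting $\mfg=\mfv_1\oplus\mfv_2\oplus\cdots$ such that $\bigoplus_{i\ge j}\mfv_i$ is the $j$th term of the lower central series, and let $\delta_t$ act on $\mfv_j$ by $t^j$. Then $\det\delta_t=t^Q$. The group laws
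\[
g*_nh:=\delta_{1/n}(\delta_ng\cdot\delta_nh)
\]
are polynomial of bounded degree, and their coefficients converge as $n\to\infty$. The group $G_\infty$ is the space $\mfg$ with the limiting law. We put $\scl_n(\gamma)=\delta_{1/n}\gamma$, and let $\ab\gamma$ be the $\mfv_1$-component of $\gamma$. Lebesgue measure $dg$ is a bi-invariant Haar measure for all these laws. We normalize it so that $\Gamma$ has covolume one.

We use Pansu's theorem in the following form \cite{Pansu,Bre}. There is a left-invariant Carnot--Carath\'eodory metric $d_\infty$ on $G_\infty$, homogeneous under $\delta_t$, such that if $\scl_n(\gamma_n)\to g$ and $\scl_n(\gamma_n')\to g'$, then
\begin{equation}\label{e:pansu}
\scl_n(\gamma_n\gamma_n')\to gg',\qquad \tfrac1n\,d_S(\gamma_n,\gamma_n')\to d_\infty(g,g').
\end{equation}
Moreover $\scl_n(\gamma_n)$ is bounded if and only if $|\gamma_n|=O(n)$. Balls for $d_\infty$ are denoted $B_\infty(g,\rho)$.

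When the scale $n$ is understood, a function $\varphi$ on $G_\infty$ is also regarded as a function on $\Gamma$ and on $V$, through $\scl_n$.

\begin{lemma}\label{L:scl}
For $\varphi\in C_c(G_\infty)$ one has $n^{-Q}\sum_\gamma\varphi(\gamma)\to\int\varphi\,dg$. If $\varphi$ is also smooth, then uniformly over the edges $(x,y)$ of $\cG$,
\begin{equation}\label{e:taylor}
n\,\nabla\varphi(x,y)=\sum_i (Y_i\varphi)(y)\,\nabla\ell_{\xi_i}(x,y)+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $F$ be a bounded fundamental domain for $\Gamma$. The sets $\scl_n(\gamma)*_n\delta_{1/n}F$ partition $\mfg$ and have measure $n^{-Q}$. Those meeting a given compact set have diameters tending to zero. So the first sum is a Riemann sum.

For $s\in S$ we have $\scl_n(\gamma s)=\scl_n(\gamma)*_n\big(\ab s/n+O(n^{-2})\big)$. Taylor's formula and the convergence of the laws $*_n$ give (\ref{e:taylor}).
\end{proof}

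\subsection{Stationary functions}\hfill{}\\
The group $\Gamma$ acts ergodically on the $\sigma$-algebra of events invariant under the kernel of $\Lambda\to\Gamma$. A stationary function $F$ on $\Gamma$ is determined by $F(e)$, which is measurable for this $\sigma$-algebra. A stationary function on vertices gives one on $\Gamma$ by summation over the fibers of $\pi$.

If $F(\gamma,\gamma')\ge0$ is stationary in both variables jointly, then $\bbE F(\gamma,\gamma')$ depends only on $\gamma^{-1}\gamma'$. Hence $\bbE\sum_\gamma F(e,\gamma)=\bbE\sum_\gamma F(\gamma,e)$. We refer to this identity as \emph{mass transport}.

\begin{lemma}\label{L:equi}
Let $F$ be an integrable stationary function on $\Gamma$. Almost surely, for every $\varphi\in C_c(G_\infty)$,
\[
n^{-Q}\sum_\gamma\varphi(\gamma)F(\gamma)\longrightarrow\bbE F(e)\int\varphi\,dg .
\]
\end{lemma}
\begin{proof}
Fix $\varphi$. For constant $F$ this is Lemma~\ref{L:scl}. If $F(\gamma)=H(\gamma s)-H(\gamma)$ with $H$ bounded and stationary, summation by parts shows that the limit is zero. By ergodicity, functions of these two kinds span a dense subspace of $L^1$. The sums are dominated by a multiple of the maximal function of $|F|$ over balls about $e$. This maximal function is of weak type $(1,1)$, because balls are doubling \cite{Calderon}. The convergence follows for all $F$. To treat all $\varphi$ at once, apply this to $F$ and $|F|$ with a countable dense family of test functions.
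\end{proof}

Let $m_n$ be the measure $n^{-Q}\mu$ on $\cC$. By the lemma, $\int\varphi\,dm_n\to\theta\int\varphi\,dg$. Only countably many stationary functions will occur, and we fix a configuration for which the lemma holds for all of them.

\subsection{From the percolation to the sub-Laplacian}\label{sub:corrector}\hfill{}\\
To a function $u$ on $\cC$ we attach three functions on $\Gamma$. Let $\bar u(\gamma)$ be the average of $u$ over $A(\gamma)$, and put
\[
|\nabla u|(\gamma):=\sum_{x\in\cC,\ \pi(x)=\gamma}\ \sum_{y\sim x}|\nabla u(x,y)|,\qquad
u^\sharp(\gamma):=\sum_{\gamma'\in B(\gamma,D(\gamma))}|\nabla u|(\gamma').
\]
A shortest open path from a point of $A(\gamma)$ to a point of $A(\gamma s)$ projects into $B(\gamma,D(\gamma))$. Also, any $x\in\cC$ belongs to $A(\pi(x))$. Therefore
\begin{equation}\label{e:ext}
|\bar u(\gamma s)-\bar u(\gamma)|\le u^\sharp(\gamma)\quad(s\in S),\qquad
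|u(x)-\bar u(\pi(x))|\le u^\sharp(\pi(x)).
\end{equation}
The overlap of the balls $B(\gamma,D(\gamma))$ is measured by the stationary function
\[
W(\gamma'):=\sum_{\gamma:\ d_S(\gamma,\gamma')\le D(\gamma)}D(\gamma)^Q .
\]
It has all moments, since $\|W(e)\|_j\le\sum_\gamma\|D(e)^Q1_{D(e)\ge|\gamma|}\|_j<\infty$.

Consider the Hilbert space of antisymmetric stationary functions on the oriented open edges of $\cC$, with inner product
\[
\langle F,F'\rangle=\frac12\,\bbE\sum_{x\in\cC,\ \pi(x)=e}\ \sum_{y\sim x}F(x,y)F'(x,y).
\]
Write $\nabla\ell_\xi=\Theta_\xi+\Psi_\xi$, where $\Theta_\xi$ is the orthogonal projection of $\nabla\ell_\xi$ to the closure of the gradients of bounded stationary functions. Then
\begin{equation}\label{e:a}
a(\xi,\xi')=\langle\Psi_\xi,\Psi_{\xi'}\rangle=\langle\Psi_\xi,\nabla\ell_{\xi'}\rangle .
\end{equation}

\begin{prop}\label{P:corrector}
Almost surely $\Theta_\xi=\nabla\chi_\xi$ for a function $\chi_\xi$ on $\cC$, called the \textbf{corrector}, and:
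\begin{itemize}
\item the function $\ell_\xi-\chi_\xi$ is harmonic, that is, $\sum_{y\sim x}\Psi_\xi(x,y)=0$;
\item for $s\in S$, the function $\gamma\mapsto\bar\chi_\xi(\gamma s)-\bar\chi_\xi(\gamma)$ is stationary, integrable, and has mean zero;
\item the form $a$ is positive definite.
\end{itemize}
\end{prop}
\begin{proof}
Some sequence of gradients converges to $\Theta_\xi$ almost surely on every edge. So $\Theta_\xi$ sums to zero along cycles, and $\chi_\xi$ exists. It is unique up to an additive constant.

For bounded stationary $f$, mass transport gives
\[
0=\langle\Psi_\xi,\nabla f\rangle=-\bbE\sum_{x\in\cC,\ \pi(x)=e}f(x)\sum_{y\sim x}\Psi_\xi(x,y).
\]
Taking for $f(x)$ the sign of the inner sum proves the first item.

Whenever $\nabla u$ belongs to our Hilbert space, (\ref{e:ext}), mass transport and the Cauchy--Schwarz inequality give
\[
\bbE|\bar u(s)-\bar u(e)|\le\bbE\big(W(e)\,|\nabla u|(e)\big)\le C\|\nabla u\|.
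\]
If $f$ is bounded and stationary, so is $\bar f$, and $\bbE(\bar f(s)-\bar f(e))=0$. The second item follows by taking $u=\chi_\xi-f$ with $\|\nabla u\|$ arbitrarily small.

If $a(\xi,\xi)=0$, we may take $\chi_\xi=\ell_\xi$. The function $\bar\ell_\xi(\gamma)-\xi(\ab\gamma)$ is stationary and bounded by $CD(\gamma)$. So the mean in the second item equals $\xi(\ab s)$. The vectors $\ab s$ span $\mfv_1$, hence $\xi=0$.
\end{proof}

\section{Preparation for the main proofs}\label{sec:prep}

We first transfer the Sobolev--Poincar\'e inequality from $\Gamma$ to large balls of the cluster, and derive a mean value inequality and a compactness lemma. We then use polygonal paths to show that the corrector is sublinear.

\subsection{Analysis on regular balls}\hfill{}\\
Fix $r$ with $2Q/(Q+2)<r<2$, and put $\kappa=rQ/(Q-r)$. Then $r>1$ and $\kappa>2$. For $B\subset\Gamma$ let $\cC_B=\cC\cap\pi^{-1}(B)$. Given a constant $C_1$, call a ball $B=B(\gamma,m)$ with $m\ge100$ \textbf{regular} if
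\[
\max_{B(\gamma,6m)}D\le m,\qquad \sum_{B(\gamma,7m)}W^{2/(2-r)}\le C_1m^Q,\qquad \mu(\cC_B)\ge m^Q/C_1 .
\]

\begin{lemma}\label{L:regular}
There is a deterministic $C_1$ such that almost surely, for all $0<\epsilon<R$ and all large $n$, every ball $B(\gamma,m)$ with $|\gamma|\le Rn$ and $\epsilon n\le m\le Rn$ is regular.
\end{lemma}
\begin{proof}
The Borel--Cantelli lemma gives $\max_{|\gamma|\le n}D(\gamma)=o(n)$. For the other two conditions it suffices to consider sequences of balls with $\scl_n(\gamma)\to g$ and $m/n\to\rho>0$. By (\ref{e:pansu}), $B(\gamma,m)$ eventually contains $\scl_n^{-1}B_\infty(g,\rho/2)$, and $B(\gamma,7m)$ is mapped into $B_\infty(g,8\rho)$. Both limiting balls have volume a fixed multiple of $\rho^Q$. Now apply Lemma~\ref{L:equi}.
\end{proof}

\begin{prop}[Sobolev--Poincar\'e inequality]\label{P:SP}\hfill{}\\
Let $B=B(\gamma,m)$ be regular. For every function $u$ on $\cC$ there is $b\in\bbR$ with
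\[
\Big(m^{-Q}\sum_{B}|\bar u-b|^\kappa+m^{-Q}\sum_{\cC_B}|u-b|^\kappa\Big)^{1/\kappa}
\le Cm\Big(m^{-Q}\sum_{B(\gamma,7m)}|\nabla u|^2\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
For $f$ on $\Gamma$ let $\partial f(\gamma')=\max_{s\in S}|f(\gamma's)-f(\gamma')|$. We use two standard inequalities on groups of growth degree $Q$ \cite{VSC}. First, $\|f\|_\kappa\le C\|\partial f\|_r$ for finitely supported $f$. Second,
\[
\|f-b\|_{\ell^r(B(\gamma,2m))}\le Cm\|\partial f\|_{\ell^r(B(\gamma,6m))},
\]
where $b$ is the average of $f$ on $B(\gamma,2m)$. Applying the first to $f-b$ times a linear cutoff, and then the second, gives
\[
\|f-b\|_{\ell^\kappa(B)}\le C\|\partial f\|_{\ell^r(B(\gamma,6m))}.
\]
Take $f=\bar u$. By (\ref{e:ext}) and $\|\cdot\|_\kappa\le\|\cdot\|_r$, both $\|\bar u-b\|_{\ell^\kappa(B)}$ and $\|u-b\|_{\ell^\kappa(\cC_B)}$ are at most $C\|u^\sharp\|_{\ell^r(B(\gamma,6m))}$. Two applications of H\"older's inequality give
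\[
\sum_{B(\gamma,6m)}(u^\sharp)^r\le C\sum_{B(\gamma,7m)}W|\nabla u|^r
\le Cm^{Q(1-r/2)}\Big(\sum_{B(\gamma,7m)}|\nabla u|^2\Big)^{r/2}.
\]
Since $Q/r=1+Q/\kappa$, this is the claim.
\end{proof}

Let $\cE(u,v)=\frac12\sum_x\sum_{y\sim x}\nabla u\,\nabla v$, and $\cE(u)=\cE(u,u)$. A function $u(t,x)$ is \textbf{caloric} if $\partial_tu=\Delta u$.

\begin{prop}[Mean value inequality]\label{P:MV}\hfill{}\\
Let $B(\gamma,m)$ be regular, and put $Z(\rho)=(t_0-\rho^2,t_0]\times\cC_{B(\gamma,\rho)}$. If $u$ is caloric on $Z(m)$, then
\[
\sup_{Z(m/2)}u^2\le Cm^{-Q-2}\iint_{Z(m)}u^2\,d\mu\,dt .
\]
\end{prop}
\begin{proof}
This is Moser's iteration. Let $m/2\le\rho'<\rho\le m$ with $h=\rho-\rho'\ge4$. Choose a cutoff $0\le\eta(t,x)\le1$ that equals $1$ on $Z(\rho')$, vanishes at time $t_0-\rho^2$ and outside $\cC_{B(\gamma,\rho-2)}$, and satisfies $|\nabla\eta|\le2/h$ and $|\partial_t\eta|\le h^{-2}$.

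Let $v$ be caloric, or non-negative with $\partial_tv\le\Delta v$. Multiply by $\eta^2v\mu$, sum over $x$, and use the identity
\[
\cE(v,\eta^2v)=\cE(\eta v)-\frac12\sum_x\sum_{y\sim x}v(x)v(y)\,\nabla\eta(x,y)^2 .
\]
After integration in time this gives
\begin{equation}\label{e:energy}
\sup_t\int(\eta v)^2d\mu+\int\cE(\eta v)\,dt\le Ch^{-2}\iint_{Z(\rho)}v^2\,d\mu\,dt .
\end{equation}

For the rest of the proof normalize $\mu$ by $m^{-Q}$ and $dt$ by $m^{-2}$. Apply Proposition~\ref{P:SP} to $w=\eta v$ at a fixed time. The lower bound on $\mu(\cC_B)$ gives $|b|\le C(\|w\|_2+\|w-b\|_2)$, with norms over $\cC_B$. Hence
\[
\|w\|_\kappa^2\le C\big(m^{2-Q}\cE(w)+\|w\|_2^2\big).
\]
With $\alpha=2-2/\kappa>1$, H\"older's inequality gives $\|w\|_{2\alpha}^{2\alpha}\le\|w\|_\kappa^2\|w\|_2^{2\alpha-2}$. Put $Z_j=Z(m(1+2^{-j})/2)$ and $J=\lfloor\log_2m\rfloor-4$. Combining the last two inequalities with (\ref{e:energy}), we get
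\[
\|v\|_{L^{2\alpha}(Z_{j+1})}\le C2^j\|v\|_{L^2(Z_j)}\qquad(0\le j\le J).
\]
By convexity this applies to $v=|u|^{\alpha^j}$. Iteration gives $\|u\|_{L^{2\alpha^J}(Z_J)}\le C\|u\|_{L^2(Z_0)}$. Finally, the first term of (\ref{e:energy}) for $v=|u|^{\alpha^J}$ gives
\[
\sup_{Z(m/2)}|u|\le(Cm^{Q+2})^{1/(2\alpha^J)}\,\|u\|_{L^{2\alpha^J}(Z_J)}.
\]
The prefactor is bounded, because $\alpha^J$ grows like a positive power of $m$.
\end{proof}

Let $I$ be a compact interval, $U\subset G_\infty$ an open set, and $u_n(t,x)$ functions defined for $t\in I$ and $x\in\cC\cap\scl_n^{-1}U$. We say that $u_n\to u$ \textbf{strongly} if for every compact $U'\subset U$ and every $\epsilon>0$ there is a continuous function $v$ on $I\times G_\infty$ such that, for large $n$, the following three $L^2$-norms over $I\times U'$ are smaller than $\epsilon$: that of $u-v$ for $dt\,dg$, that of $u_n-v$ for $dt\,dm_n$, and that of $\bar u_n-v$ for $dt$ times $n^{-Q}$ times counting measure.

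\begin{lemma}[Compactness]\label{L:compact}\hfill{}\\
Assume that $\iint u_n^2\,dm_n\,dt$ and $\int n^{2-Q}\sum|\nabla u_n|^2\,dt$ are bounded over $I\times U'$ for each compact $U'\subset U$. Assume also that for each $\varphi\in C_c^\infty(U)$ the functions $t\mapsto\int u_n\varphi\,dm_n$ are equicontinuous. Then a subsequence of $(u_n)$ converges strongly.
\end{lemma}
\begin{proof}
Fix $U'$ and a small $\epsilon$, and let $\{g_i\}$ be a maximal $\epsilon/2$-separated subset of $U'$. Choose continuous functions $\varphi_i\ge0$, supported in $B_\infty(g_i,\epsilon)$, with sum $1$ on $U'$. Choose smooth functions $0\le\psi_i\le1$, equal to $1$ on $B_\infty(g_i,\epsilon)$ and supported in $B_\infty(g_i,2\epsilon)$. By the Arzel\`a--Ascoli theorem, along a subsequence the averages
\[
b_{i,n}(t)=\int u_n\psi_i\,dm_n\Big/\int\psi_i\,dm_n
\]
converge uniformly to functions $b_i(t)$. Put $v=\sum b_i\varphi_i$.

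Apply Proposition~\ref{P:SP} to balls of radius $3\epsilon n$ whose rescaled centers tend to $g_i$, and lower the exponent from $\kappa$ to $2$. Since $\int\psi_i\,dm_n\ge c\epsilon^Q$, the constant $b$ may be replaced by $b_{i,n}(t)$. The balls $B_\infty(g_i,22\epsilon)$ have overlap bounded independently of $\epsilon$. Summing over $i$ and integrating in $t$ shows that the norms of $u_n-v$ and $\bar u_n-v$ are eventually at most $C\epsilon$.

Take a diagonal subsequence over an exhaustion of $U$ and $\epsilon\to0$. By Lemma~\ref{L:scl} the functions $v$ form a Cauchy family in $L^2_{\rm loc}(dt\,dg)$, and we let $u$ be their limit.
\end{proof}

Suppose that $u_n\to u$ strongly and that the $u_n$ are uniformly bounded. Then for every integrable stationary function $F$ on $\cC$ and every $\varphi\in C_c(I\times U)$,
\begin{equation}\label{e:product}
\int n^{-Q}\sum_{x\in\cC}u_n\varphi F\,dt\longrightarrow\Big(\bbE\sum_{x\in\cC,\ \pi(x)=e}F(x)\Big)\iint u\varphi\,dg\,dt .
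\end{equation}
Indeed, for bounded $F$ replace $u_n$ by $v$ and use Lemma~\ref{L:equi}. In general truncate $F$, and apply the same lemma to the absolute value of the remainder.

\subsection{An ergodic theorem along thick polygonal paths}\hfill{}\\
Given $s_1,\dots,s_k\in S$ and $t_1,\dots,t_k\ge0$, put
\begin{equation}\label{e:poly}
\alpha_n=s_1^{\lfloor t_1n\rfloor}\cdots s_k^{\lfloor t_kn\rfloor},\qquad
g=\exp(t_1\ab s_1)\cdots\exp(t_k\ab s_k)\in G_\infty .
\end{equation}
Then $\scl_n(\alpha_n)\to g$ by (\ref{e:pansu}). Every element of $G_\infty$ arises in this way, because $S$ is symmetric and the vectors $\ab s$ generate the Lie algebra. The following is an averaged form of the ergodic theorem along polygonal paths of \cite{CF}, for additive cocycles.

\begin{theorem}\label{T:poly}\hfill{}\\
Let $f$ be a random function on $\Gamma$ whose increments $b_s(\gamma)=f(\gamma s)-f(\gamma)$, $s\in S$, are stationary and integrable. Almost surely, for every path {\rm(\ref{e:poly})} and every $\psi\in C_c(G_\infty)$,
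\[
n^{-Q}\sum_\gamma\psi(\gamma)\,\frac{f(\gamma\alpha_n)-f(\gamma)}{n}\longrightarrow\Big(\sum_{j=1}^kt_j\,\bbE b_{s_j}(e)\Big)\int\psi\,dg .
\]
\end{theorem}
\begin{proof}
Let $\alpha_{j,i}=s_1^{\lfloor t_1n\rfloor}\cdots s_{j-1}^{\lfloor t_{j-1}n\rfloor}s_j^i$ be the points on the $j$th side of the path. Telescoping along the path and changing variables turns the left-hand side into
\[
\sum_{j=1}^kn^{-Q}\sum_\gamma w_{j,n}(\gamma)\,b_{s_j}(\gamma),\qquad
w_{j,n}(\gamma)=\frac1n\sum_{0\le i<\lfloor t_jn\rfloor}\psi\big(\scl_n(\gamma\alpha_{j,i}^{-1})\big).
\]
Let $g_j(t)=\lim_n\scl_n(\alpha_{j,\lfloor tn\rfloor})$, and put
\[
w_j(h)=\int_0^{t_j}\psi\big(h\,g_j(t)^{-1}\big)\,dt .
\]
Then $w_j\in C_c(G_\infty)$ and $\int w_j=t_j\int\psi$. By (\ref{e:pansu}), the difference $w_{j,n}-w_j\circ\scl_n$ tends to zero uniformly, and it is supported in a ball of radius $O(n)$. Lemma~\ref{L:equi}, applied to $b_{s_j}$ and $|b_{s_j}|$, finishes the proof.
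\end{proof}

\begin{cor}[Sublinearity of the corrector]\label{C:sub}\hfill{}\\
Almost surely, $\max\{|\chi_\xi(x)|: x\in\cC,\ |\pi(x)|\le n\}=o(n)$ for every $\xi\in\mfv_1^*$.
\end{cor}
\begin{proof}
By linearity we may fix $\xi$, and we drop it from the notation. Fix a non-zero $\psi_0\ge0$ in $C_c(G_\infty)$. Put $u_n=(\chi-c_n)/n$, with $c_n$ chosen so that $\int u_n\psi_0\,dm_n=0$. Lemma~\ref{L:equi} for $|\nabla\chi|^2$ and Proposition~\ref{P:SP} give the hypotheses of Lemma~\ref{L:compact}, with $U=G_\infty$ and no dependence on $t$.

Let $u$ be a strong limit of a subsequence. Apply Theorem~\ref{T:poly} to $f=\bar\chi$, whose increments have mean zero by Proposition~\ref{P:corrector}. We obtain
\[
\int\psi(h)\big(u(hg)-u(h)\big)\,dh=0\qquad(\psi\in C_c(G_\infty),\ g\in G_\infty).
\]
So $u$ is constant, and the choice of $c_n$ forces $u=0$. Thus $u_n\to0$ in $L^2(m_n)$ over compact sets, along the full sequence.

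Now let $x\in\cC$ with $|\pi(x)|\le n$, and fix $\epsilon>0$. The function $\ell-\ell(x)-(\chi-c_n)$ is harmonic. Its root mean square over $\cC_{B(\pi(x),\epsilon n)}$ is at most $C\epsilon n+o(n)$, uniformly in $x$. By Proposition~\ref{P:MV}, $|\chi(x)-c_n|\le C\epsilon n+o(n)$. As $\epsilon$ is arbitrary, $|\chi(x)-c_n|=o(n)$ uniformly. Taking one fixed $x$ shows that $c_n=o(n)$.
\end{proof}

\section{Proofs of Theorems~\ref{T:limit}, \ref{T:harmonic} and \ref{T:Bernoulli}}\label{sec:proof}

There are four steps.
\begin{enumerate}
\item Bounded caloric functions on $\cC$ converge, after rescaling and along subsequences, to solutions of $\partial_tu=Lu$.
\item Applied to the semigroup and then to the heat kernel, this gives Theorem~\ref{T:limit}.
\item Applied to harmonic functions on a geometric sequence of scales, it gives Theorem~\ref{T:harmonic}.
\item For Bernoulli percolation, local uniqueness gives tameness and the regularity of much smaller balls.
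\end{enumerate}

\subsection{Limits of caloric functions}

\begin{prop}\label{P:hom}
Let $I\subset\bbR$ be an open interval and $U\subset G_\infty$ an open set. Let $u_n$ be solutions of $\partial_tu_n=n^2\Delta u_n$ on $I\times(\cC\cap\scl_n^{-1}U)$, uniformly bounded over each compact subset of $I\times U$. Then there are a subsequence and a smooth solution of $\partial_tu=Lu$ such that
\[
u_n(t,x)-u(t,\scl_n(x))\to0
\]
uniformly over compact subsets of $I\times U$.
\end{prop}
\begin{proof}
By a diagonal argument we may shrink $I$ and $U$. So assume that the $u_n$ are uniformly bounded and, by (\ref{e:energy}), that $\int n^{2-Q}\sum|\nabla u_n|^2dt$ is bounded. For $\varphi\in C_c^\infty(U)$ the derivative
\[
\frac d{dt}\int u_n\varphi\,dm_n=-n^{2-Q}\cE(u_n,\varphi)
\]
is then bounded in $L^2(I)$. Lemma~\ref{L:compact} gives a subsequence converging strongly to a bounded function $u$.

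\emph{The equation.} For every finitely supported test function $\zeta(t,x)$ that is smooth and compactly supported in time,
\begin{equation}\label{e:weak}
\iint u_n\,\partial_t\zeta\,dm_n\,dt=\int n^{2-Q}\cE(u_n,\zeta)\,dt .
\end{equation}
Take $\zeta=\varphi\in C_c^\infty(I\times U)$, and put $\psi_i=Y_i\varphi$. Write $\ell_i,\chi_i,\Psi_i$ for the objects attached to $\xi_i$. By (\ref{e:taylor}), the right-hand side of (\ref{e:weak}) equals
\begin{equation}\label{e:split}
\sum_i\int\frac{n^{-Q}}2\sum_x\sum_{y\sim x}n\nabla u_n(x,y)\,\psi_i(y)\,\big(\nabla\chi_i+\Psi_i\big)(x,y)\,dt+o(1).
\end{equation}

For the terms with $\nabla\chi_i$, use
\[
\psi_i(y)\nabla\chi_i=\nabla(\psi_i\chi_i)-\chi_i(x)\nabla\psi_i .
\]
The second summand is uniformly $o(1)$ by Corollary~\ref{C:sub}, so it contributes $o(1)$. By (\ref{e:weak}) with $\zeta=\psi_i\chi_i/n$, the first summand contributes $\iint u_n\,\partial_t\psi_i\,(\chi_i/n)\,dm_n\,dt$. This also tends to zero.

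For the terms with $\Psi_i$, use
\[
\psi_i(y)\nabla u_n=\nabla(\psi_iu_n)-u_n(x)\nabla\psi_i .
\]
The first summand contributes nothing, because $\sum_{y\sim x}\Psi_i(x,y)=0$. In the second, expand $n\nabla\psi_i$ by (\ref{e:taylor}), replace $(Y_j\psi_i)(y)$ by $(Y_j\psi_i)(x)$, and apply (\ref{e:product}) to
\[
F(x)=\frac12\sum_{y\sim x}\Psi_i(x,y)\,\nabla\ell_j(x,y).
\]
The mean of $F$ over a fiber is $a(\xi_i,\xi_j)$, by (\ref{e:a}). The left-hand side of (\ref{e:weak}) is handled by (\ref{e:product}) with $F=\mu$. Altogether,
\[
\theta\iint u\,\partial_t\varphi\,dg\,dt=-\sum_{i,j}a(\xi_i,\xi_j)\iint u\,Y_jY_i\varphi\,dg\,dt .
\]
Hence $\partial_tu=Lu$ in the sense of distributions. By H\"ormander's theorem \cite{Hor}, $u$ is smooth.

\emph{Uniform convergence.} Since $u$ is continuous, strong convergence implies that $u_n-u\to0$ in $L^2(dt\,dm_n)$ over compact sets. Let $(t,\scl_n(x))$ range over a compact set. Apply Proposition~\ref{P:MV}, with radius $\epsilon n$ and the original time scale, to the function $u_n$ minus the constant $u(t,\scl_n(x))$. It bounds $|u_n(t,x)-u(t,\scl_n(x))|$ by $o(1)$ plus $C$ times the oscillation of $u$ on a cylinder of radius $2\epsilon$. Let $n\to\infty$ and then $\epsilon\to0$.
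\end{proof}

\subsection{Proof of Theorem~\ref{T:limit}}\hfill{}\\
\emph{The semigroup.} For $\varphi\in C_c^\infty(G_\infty)$ let $v_n(t,x)=E_x\varphi(\scl_n(X_{n^2t}))$. These functions are bounded, so Proposition~\ref{P:hom} applies on $(0,\infty)\times G_\infty$. Let $v$ be a subsequential limit. The semigroup does not increase $\cE$, so for $\psi\in C_c^\infty(G_\infty)$,
\[
\Big|\int(v_n(t)-\varphi)\,\psi\,dm_n\Big|\le t\,n^{2-Q}\cE(\varphi)^{1/2}\cE(\psi)^{1/2}\le Ct .
\]
Thus $v(s)\to\varphi$ weak-$*$ in $L^\infty$ as $s\to0$. Since $v$ is a bounded smooth solution, It\^o's formula gives $v(t,g)=\int k_{t-s}(g,h)v(s,h)\,dh$ for $0<s<t$. Letting $s\to0$ identifies $v$. Hence, along the full sequence,
\begin{equation}\label{e:semigroup}
E_x\varphi(\scl_n(X_{n^2t}))-\int k_t(\scl_n(x),h)\,\varphi(h)\,dh\longrightarrow0,
\end{equation}
uniformly for $(t,\scl_n(x))$ in compact subsets of $(0,\infty)\times G_\infty$. As $k_t(g,\cdot)$ has mass one, (\ref{e:semigroup}) extends to all bounded continuous $\varphi$.

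\emph{The local limit theorem.} Let $(t,\scl_n(x))$ lie in such a compact set, and put $s=n^2t/2$. Proposition~\ref{P:MV}, on a ball of radius a small multiple of $n$, gives $|e^{s\Delta}f(x)|\le Cn^{-Q/2}\|f\|_{\ell^2(\mu)}$ for all $f$. By duality $\|q_s(x,\cdot)\|_{\ell^2(\mu)}\le Cn^{-Q/2}$. The semigroup property and the Cauchy--Schwarz inequality now show that $n^Qq_{n^2t}(x,y)$ is bounded over compact sets.

Suppose that $\scl_n(x_n)\to g$. Proposition~\ref{P:hom} applies to $u_n(t,y)=n^Qq_{n^2t}(x_n,y)$. Since $\int u_n(t)\varphi\,dm_n=v_n(t,x_n)$, every limit $u$ satisfies
\[
\theta\int u(t,h)\varphi(h)\,dh=\int k_t(g,h)\varphi(h)\,dh .
\]
So $u=\theta^{-1}k_t(g,\cdot)$. The sequence $x_n$ was arbitrary, which proves (ii).

\emph{The invariance principle.} Put $X^n_t=\scl_n(X_{n^2t})$. The Markov property and (\ref{e:semigroup}) give convergence of the finite-dimensional distributions.

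Let $\tau_\rho$ be the first time at which $d_\infty(X^n_0,X^n_t)\ge\rho$. If $\tau_\rho\le t$, then $X^n_{2t}$ is at distance at least $\rho/2$ from $X^n_0$ or from $X^n_{\tau_\rho}$. The jumps of $X^n$ from points of a compact set are uniformly $o(1)$. So the strong Markov property and (\ref{e:semigroup}), used only at times in $[t,2t]$, give for every compact $U'\subset G_\infty$
\[
\limsup_{n\to\infty}\ \sup_{\scl_n(x)\in U'}P_x(\tau_\rho\le t)\ \le\ 2\sup_{t\le s\le2t}\ \int_{d_\infty(e,h)\ge\rho/2}k_s(e,h)\,dh .
\]
By homogeneity of $L$, the right-hand side tends to zero with $t/\rho^2$. Letting $\rho\to\infty$ gives compact containment. Letting $t\to0$, and using the strong Markov property again, verifies Aldous's tightness criterion. This proves (i) in continuous time.

The continuous-time walk is the discrete-time walk evaluated at an independent Poisson process of rate one. The discrete-time statement follows from the law of large numbers for that process and the continuity of the limit. \qed

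\subsection{Proof of Theorem~\ref{T:harmonic}}\hfill{}\\
\emph{Harmonic polynomials.} Let $\cH_k=\cP_k\cap\ker L$, normed by the supremum $|\cdot|$ over $B_\infty(e,1)$. Choose the basis so that $L=\sum Y_i^2$, and regard $\xi_1$ as a function on $G_\infty$. For a homogeneous polynomial $P$,
\[
L(\xi_1^{j+2}P)=(j+2)(j+1)\,\xi_1^jP+2(j+2)\,\xi_1^{j+1}Y_1P+\xi_1^{j+2}LP .
\]
Induction on the degree of $P$ shows that $L:\cP_k\to\cP_{k-2}$ is onto (compare \cite{MPTY}). So $\dim\cH_k=\dim\cP_k-\dim\cP_{k-2}$.

If $Lh=0$ on $B_\infty(e,1)$, let $Th$ be the Taylor polynomial of $h$ at $e$ of weighted degree at most $k$. It lies in $\cH_k$, since $L$ is homogeneous. Interior estimates for the hypoelliptic operator $L$ and equivalence of norms on $\cH_k$ give constants $C_0,c_0>0$ such that for all $M\ge2$ and $P\in\cH_k$,
\begin{equation}\label{e:cont}
\sup_{B_\infty(e,1/M)}|h-Th|\le C_0M^{-k-1}\sup_{B_\infty(e,1)}|h|,\qquad
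|P\circ\delta_{1/M}|\ge c_0M^{-k}|P| .
\end{equation}
By the interior estimates and the Hahn--Banach theorem, $Th=\int h\,d\nu$ for a finite $\cH_k$-valued measure $\nu$ on the closed ball of radius $1/2$.

\emph{A discrete Taylor polynomial.} Let $\cC(n)=\cC\cap\scl_n^{-1}B_\infty(e,1)$, and $\|u\|_n=\max_{\cC(n)}|u|$. Choose measurably a point $x_n(g)\in\cC$ whose image under $\scl_n$ is nearest to $g$, and put
\[
T_nu=\int u(x_n(g))\,d\nu(g)\in\cH_k .
\]
The sets $\scl_n(\cC)$ become dense on compact sets, so $|T_nu|\le C\|u\|_n$ for large $n$.

Fix an integer $M\ge2$. We claim that there is $n_0$ such that for all $n\ge n_0$ and all $u$ harmonic on $\cC(Mn)$,
\begin{align}
\|u\|_n&\le|T_nu|+2C_0M^{-k-1}\|u\|_{Mn},\label{e:one}\\
|T_nu|&\ge c_0M^{-k}\big(|T_{Mn}u|-\tfrac14\|u\|_{Mn}\big).\label{e:two}
\end{align}
Otherwise take a sequence of counterexamples with $n\to\infty$ and $\|u\|_{Mn}=1$. By Proposition~\ref{P:hom} at scale $Mn$, a subsequence converges locally uniformly to a function $h$ on $B_\infty(e,1)$ with $Lh=0$ and $|h|\le1$. Then $T_{Mn}u\to Th$ and $T_nu\to(Th)\circ\delta_{1/M}$, which contradicts (\ref{e:cont}).

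From now on $n_0$ and $n\ge n_0$ are powers of $M$. Say that $u$ is \emph{dominated at $n$} if $\|u\|_n\le2|T_nu|$. If $u$ is harmonic on $\cC(Mn)$ and dominated at $Mn$, then (\ref{e:two}) gives
\begin{equation}\label{e:three}
\|u\|_{Mn}\le4c_0^{-1}M^k|T_nu|\le C_2M^k\|u\|_n,
\end{equation}
with $C_2$ independent of $M$. Take $M\ge8C_0/c_0$. Then (\ref{e:one}) and (\ref{e:three}) show that $u$ is dominated at $n$. So domination passes to all smaller scales down to $n_0$. It follows that if $u$ is harmonic on $\cC(n)$ and dominated at $n$, then
\begin{equation}\label{e:four}
\|u\|_{M^jn_0}\le2\,(C_2M^k)^j\,|T_{n_0}u|\qquad\text{whenever }n_0\le M^jn_0\le n .
\end{equation}

\emph{The upper bound.} Fix $\beta<\beta'<k+1$, and take $M$ so large that also $2C_0M^{\beta'-k-1}\le1/2$. Let $u$ be harmonic on $\cC$ with $\|u\|_n=O(n^\beta)$. Then $\|u\|_{Mn}\le M^{\beta'}\|u\|_n$ for infinitely many $n$. At each such $n$, the function $u$ is dominated, by (\ref{e:one}). So (\ref{e:four}) holds for all $j$. Hence $T_{n_0}$ maps the space of these functions injectively into $\cH_k$.

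\emph{The lower bound.} Suppose that $\beta>k$, and take $M$ so large that also $C_2M^k\le M^\beta$. For $P\in\cH_k$ define
\[
u_{n,P}(x)=\int_2^3E_x\,P\big(X^n_{\sigma_\rho}\big)\,d\rho,
\]
where $\sigma_\rho$ is the exit time of $X^n$ from $B_\infty(e,\rho)$. This function is harmonic on $\cC(n)$ and linear in $P$.

At an unbounded continuous path, the exit point from $B_\infty(e,\rho)$ depends continuously on the path for all but countably many $\rho$. The $L$-diffusion is almost surely unbounded, since its projection to $\mfv_1$ is a Brownian motion. So Theorem~\ref{T:limit}(i) and optional stopping give $u_{n,P}-P\to0$ uniformly on $\cC(n)$. Hence $T_nu_{n,P}\to P$. For large $n$, every $u_{n,P}$ with $P\ne0$ is therefore non-zero and dominated at $n$.

By (\ref{e:four}), the map $P\mapsto T_{n_0}u_{n,P}$ is injective, hence bijective. Given $P_0\in\cH_k$, choose $P=P(n)$ with $T_{n_0}u_{n,P}=P_0$. By (\ref{e:four}) again, a subsequence of these functions converges pointwise to a harmonic function $u$ on $\cC$ with $\|u\|_n=O(n^\beta)$. Since $T_{n_0}$ involves only finitely many values, $T_{n_0}u=P_0$. Thus $T_{n_0}$ is onto $\cH_k$.

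For $\beta=0$ the constants attain the bound. For $\beta=1$ use the constants and the functions $\ell_{\xi_i}-\chi_{\xi_i}$. By Corollary~\ref{C:sub} they have linear growth and are linearly independent. \qed

\subsection{Proof of Theorem~\ref{T:Bernoulli}}\label{sub:Bernoulli}\hfill{}\\
Fix $p>p_c(\cG)$. The product measure is ergodic under $\Lambda$, because all orbits of edges are infinite. For $o\in V$ let $B_\cG(o,n)$ be the ball in $\cG$, and let $U_n(o)$ be the event that
\begin{itemize}
\item some open path starts in $B_\cG(o,n/10)$ and reaches distance $n$ from $o$, and
\item any two open paths in $B_\cG(o,n)$ that start in $B_\cG(o,n/5)$ and reach distance $n/2$ from $o$ are connected by an open path in $B_\cG(o,n)$.
\end{itemize}
Contreras, Martineau and Tassion \cite[Proposition 1.3]{CMT} proved that
\[
\bbP(U_n(o))\ge1-e^{-\sqrt n}\qquad\text{for all large }n .
\]

\emph{Tameness.} Let $N=N(o)\ge10$ be the least integer such that $U_n(o)$ holds for all $n\ge N$. It has all moments. For $n\ge N$, the path provided by $U_{2n}(o)$ starts in $B_\cG(o,n/5)$, so it is connected to the path provided by $U_n(o)$. Hence an infinite cluster meets $B_\cG(o,N/10)$.

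Any two points of $B_\cG(o,n/5)$ that lie in infinite clusters are connected inside $B_\cG(o,n)$. So the infinite cluster is unique, and two such points are at $d_\omega$-distance at most $Cn^Q$. Since $\pi$ is a quasi-isometry, the sets $A(\pi(o)s)$, $s\in S$, lie in $B_\cG(o,CN)$. Therefore $D(\pi(o))\le CN^Q$, and the percolation is tame.

\emph{Concentration.} Let $F(\gamma)$ be one of $D(\gamma)$, $W(\gamma)^{2/(2-r)}$ and $\mu(\cC_{\{\gamma\}})$. We claim that for every $j$ and every finite non-empty set $H\subset\Gamma$,
\begin{equation}\label{e:conc}
\bbP\Big(\Big|\frac1{|H|}\sum_{\gamma\in H}F(\gamma)-\bbE F(e)\Big|>\frac12\,\bbE F(e)\Big)\le C_j|H|^{-j}.
\end{equation}
If $N(o)\le n$, then a vertex of $B_\cG(o,n/5)$ belongs to $\cC$ exactly when an open path joins it to distance $n/2$ from $o$. So on the event $N(o)\le n$, the values $D(\pi(o))$ and $\mu(\cC_{\{\pi(o)\}})$ agree with functions of the edges within distance $Cn^Q$ of $o$. In the sum defining $W(\gamma')$, the probability that a term with $d_S(\gamma,\gamma')>n$ occurs decays faster than any power of $n$.

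Consequently, for every $l$ there are identically distributed variables $0\le F_l(\gamma)\le l$, each depending only on the edges over $B(\gamma,l)$, with
\[
\bbP(F(\gamma)\ne F_l(\gamma))\le C_jl^{-j}\qquad\text{for all }j .
\]
In particular $\bbE F_l(e)\to\bbE F(e)$. Take $l=|H|^{1/(10Q)}$, and split $H$ into at most $Cl^Q$ subsets that are $3l$-separated. Within each subset the variables $F_l(\gamma)$ are independent. By Hoeffding's inequality, the sum over a given subset deviates from its mean by more than $c|H|l^{-Q}$ with probability at most $2\exp(-c'|H|l^{-2Q-2})$. A union bound gives (\ref{e:conc}).

\emph{Gaussian bounds.} Put $\eta=1/(6Q+12)$. By (\ref{e:conc}), the moments of $D$ and the Borel--Cantelli lemma, the following hold almost surely for all large integers $R$, with deterministic constants.
\begin{itemize}
\item[(a)] Every ball $B(\gamma,m)$ with $|\gamma|\le10R$ and integer radius $R^\eta\le m\le10R$ is regular.
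\item[(b)] For all $y,z\in\cC_{B(e,20R)}$ one has $d_\omega(y,z)\le C\max\big(d_S(\pi(y),\pi(z)),R^\eta\big)$.
\end{itemize}
For (b), fix a geodesic in $\Gamma$ between each pair of points. Then $d_\omega(y,z)$ is at most the sum of $D$ along the geodesic from $\pi(y)$ to $\pi(z)$. Apply (\ref{e:conc}) to its vertex set, enlarged to $\lceil R^\eta\rceil$ points if it has fewer.

We now use Barlow's criterion \cite[Theorem 5.7]{Barlow}; see also \cite[Theorem 2.2]{BH}. It concerns a graph in which all balls satisfy $\mu(B_\omega(y,m))\le Cm^Q$, as they do in $(\cC,d_\omega)$. Call a ball \emph{good} if $\mu(B_\omega(y,m))\ge cm^Q$ and, for all $u$,
\[
\min_{b\in\bbR}\sum_{B_\omega(y,m)}(u-b)^2\mu\ \le\ Cm^2\sum_{z\sim z'\text{ in }B_\omega(y,Cm)}\nabla u(z,z')^2 .
\]
Suppose that for all large $R$, every ball $B_\omega(y,m)\subset B_\omega(x,R)$ with $R^{1/(3Q+6)}\le m\le R$ is good. The criterion states that the two bounds of Theorem~\ref{T:Bernoulli} then hold for all large $t$, with constants depending only on $Q$ and on those above.

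Fix $x$, and consider such a ball with $R$ large. Then $|\pi(y)|\le2R$ and $m\ge R^{2\eta}$. By (b),
\[
\cC_{B(\pi(y),cm)}\subset B_\omega(y,m)\subset\cC_{B(\pi(y),m)},\qquad
\cC_{B(\pi(y),7m+1)}\subset B_\omega(y,Cm).
\]
The volume bound now follows from (a), and the Poincar\'e inequality from (a) and Proposition~\ref{P:SP}. So the ball is good, and Theorem~\ref{T:Bernoulli} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Alex} G.~K. Alexopoulos, \emph{Random walks on discrete groups of polynomial volume growth}, Ann. Probab. \textbf{30} (2002).

\bibitem{ADS} S. Andres, J.-D. Deuschel and M. Slowik, \emph{Harnack inequalities on weighted graphs and some applications to the random conductance model}, Probab. Theory Related Fields \textbf{164} (2016).

\bibitem{AD} S. Armstrong and P. Dario, \emph{Elliptic regularity and quantitative homogenization on percolation clusters}, Comm. Pure Appl. Math. \textbf{71} (2018).

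\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

\bibitem{Barlow} M.~T. Barlow, \emph{Random walks on supercritical percolation clusters}, Ann. Probab. \textbf{32} (2004).

\bibitem{BH} M.~T. Barlow and B.~M. Hambly, \emph{Parabolic Harnack inequality and local limit theorem for percolation clusters}, Electron. J. Probab. \textbf{14} (2009).

\bibitem{BBOS} J. B\"aumler, N. Berger, T. Orenshtein and M. Slowik, \emph{Invariance principles for rough walks in random conductances}, arXiv:2603.18748.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. \textbf{43} (2015).

\bibitem{BB} N. Berger and M. Biskup, \emph{Quenched invariance principle for simple random walk on percolation clusters}, Probab. Theory Related Fields \textbf{137} (2007).

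\bibitem{Bre} E. Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. \textbf{8} (2014).

\bibitem{Calderon} A.~P. Calder\'on, \emph{A general ergodic theorem}, Ann. of Math. \textbf{58} (1953).

\bibitem{Cantrell} M. Cantrell, \emph{Differentiability of integrable measurable cocycles between nilpotent groups}, arXiv:1509.08966.

\bibitem{CF} M. Cantrell and A. Furman, \emph{Asymptotic shapes for ergodic families of metrics on nilpotent groups}, arXiv preprint (2015).

\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion, \emph{Supercritical percolation on graphs of polynomial growth}, Duke Math. J. \textbf{173} (2024).

\bibitem{DNS} J.-D. Deuschel, T.~A. Nguyen and M. Slowik, \emph{Quenched invariance principles for the random conductance model on a random graph with degenerate ergodic weights}, Probab. Theory Related Fields \textbf{170} (2018).

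\bibitem{FO} J. Fischer and F. Otto, \emph{A higher-order large-scale regularity theory for random elliptic operators}, Comm. Partial Differential Equations \textbf{41} (2016).

\bibitem{FTT} B. Franchi, N. Tchou and M.~C. Tesi, \emph{Div--curl type theorem, H-convergence and Stokes formula in the Heisenberg group}, Commun. Contemp. Math. \textbf{8} (2006).

\bibitem{GP} C. Gorski and E.~B. Procaccia, \emph{Chemical distance in graphs of polynomial growth}, arXiv preprint (2025).

\bibitem{Hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967).

\bibitem{JKO} V.~V. Jikov, S.~M. Kozlov and O.~A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.

\bibitem{MP} P. Mathieu and A. Piatnitski, \emph{Quenched invariance principles for random walks on percolation clusters}, Proc. R. Soc. A \textbf{463} (2007).

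\bibitem{MPTY} T. Meyerovitch, I. Perl, M. Tointon and A. Yadin, \emph{Polynomials and harmonic functions on discrete groups}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{Pansu} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems \textbf{3} (1983).

\bibitem{SS} V. Sidoravicius and A.-S. Sznitman, \emph{Quenched invariance principles for walks on clusters of percolation or among random conductances}, Probab. Theory Related Fields \textbf{129} (2004).

\bibitem{Trofimov} V.~I. Trofimov, \emph{Graphs with polynomial growth}, Math. USSR-Sb. \textbf{51} (1985).

\bibitem{VSC} N.~Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
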